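# Global bi-Hölder and Sobolev regularity of optimal maps under Loeper's condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Figalli, Kim and McCann proved that optimal maps are continuous and injective in the interior of the source, for $C^4$ costs with a curvature condition on strongly $c$-convex domains. We prove that the optimal map is a bi-Hölder homeomorphism between the *closed* domains. We assume only Loeper's condition, a $C^1$ cost with bi-Lipschitz twist, mutually $c$-convex domains, and doubling measures. No strict convexity or smoothness of the boundaries is needed. For $C^{1,1}$ costs and densities bounded above and below, the map and its inverse are in $W^{1,1+\varepsilon}$ up to the boundary.

## 1. Introduction

### 1.1 Setting

Let $X,Y\subset\mathbb R^n$ be compact sets with nonempty interior. Let the cost be $c=-b$, with $b$ of class $C^1$. Smoothness of $b$ always refers to a neighbourhood of $X\times Y$. Define the *charts*
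$$q_y(x)=\nabla_y b(x,y)\ \text{ on }X,\qquad p_x(y)=\nabla_x b(x,y)\ \text{ on }Y .$$
We assume throughout that, for all $x,x'\in X$ and $y,y'\in Y$:

* **(H1)** $q_y$ and $p_x$ are $L$-bi-Lipschitz.
* **(H2)** $X_y=q_y(X)$ and $Y_x=p_x(Y)$ are convex.
* **(H3)** (Loeper's condition) $b(\cdot,y')-b(\cdot,y)$ is quasiconvex in the chart $q_y$, and $b(x',\cdot)-b(x,\cdot)$ is quasiconvex in the chart $p_x$.

Quasiconvex means having convex sublevel sets. Balls are closed, and a *convex body* is a compact convex set with nonempty interior. By invariance of domain, the charts map interiors onto interiors, and there are $r,R>0$ such that every $X_y$ and $Y_x$ contains a ball of radius $r$ and has diameter at most $R$.

Hypotheses (B0)–(B2) of [FKM1] imply (H1) and (H2) for the closures of the domains. Under these hypotheses, the weak Ma–Trudinger–Wang condition (A3w) implies (H3) [Lo, Theorem 3.2], [KM, Theorem 4.10]. In particular, so does non-negative cross-curvature. Neither (A3w) nor $c$-convexity can be dropped if optimal maps are to be continuous [Lo, MTW].

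A nonzero finite Borel measure $m$ on a convex body $Q$ is **$N$-doubling** if
$$m(K)\le N\,m\big(\tfrac12(q+K)\big)\quad\text{for all convex bodies }K\subset Q\text{ and all }q\in K.$$
A measure on $X$ or $Y$ is $N$-doubling if it is so in every chart. Densities comparable to $\operatorname{dist}(\cdot,\partial X)^a$, $a\ge0$, are examples. This follows from (H1) and the concavity of the distance to the boundary of a convex body. The case $a=0$ is that of densities bounded above and below.

Let $\mu,\nu$ be probability measures on $X,Y$. Kantorovich duality [Vi, Theorem 5.10] gives continuous functions
$$u(x)=\max_y\,[b(x,y)-v(y)],\qquad v(y)=\max_x\,[b(x,y)-u(x)]$$
such that every optimal plan is concentrated on the zero set $\Gamma$ of
$$D(x,y)=u(x)+v(y)-b(x,y)\ge0 .$$
We call $x$ and $y$ *partners* if $(x,y)\in\Gamma$. Every point of $X$ or $Y$ has a partner.

### 1.2 Previous results

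**In the interior.** Extending Caffarelli's theorem for the quadratic cost [C1], Figalli, Kim and McCann [FKM1] proved interior continuity and injectivity for non-negatively cross-curved $C^4$ costs on strongly $c$-convex domains. In [FKM2] they weakened the curvature condition to (A3w) and obtained interior Hölder continuity; see also Vétois [Ve] and Chen–Wang [CW]. Guillen and Kitagawa [GK] removed strong convexity for supports compactly contained in larger domains, and allowed quantitatively quasiconvex $C^3$ costs. De Philippis and Figalli [DF1] proved $u\in W^{2,1+\varepsilon}_{\rm loc}$ under (A3w).

**Up to the boundary, quadratic cost.** Caffarelli [C2] proved global Hölder continuity on convex domains, and Jhaveri and Savin [JS] extended this to doubling densities. Savin and Yu [SY] proved the global $W^{2,1+\varepsilon}$ estimate. The survey [DF2] asks for a boundary theory like Caffarelli's for general costs.

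**Up to the boundary, general costs.** Trudinger and Wang [TW] treat smooth data on uniformly $c$-convex domains. According to [JLLS], Li, Wang and Wang recently obtained global Sobolev and Hölder estimates under (A3w), again on uniformly $c$-convex domains. I know their work only through that description. Under the *strict* condition (A3s), Loeper's method gives global bi-Hölder estimates for smooth costs and $C^{1,\beta}$ boundaries; see Hong–Wang [HW, Theorem 5.1].

**Without boundary.** The preprint [OA] gives bi-Hölder estimates for the squared distance on closed manifolds satisfying (A3w). It concerns the cut locus, which we do not treat.

### 1.3 New results

**Theorem A.** *Let $\mu$ and $\nu$ be $N$-doubling. Then the optimal plan is unique and is induced by a homeomorphism $T:X\to Y$ with*
$$|Tx-Tx'|\le C|x-x'|^\alpha,\qquad |x-x'|\le C|Tx-Tx'|^\alpha\qquad(x,x'\in X).$$
*Here $\alpha\in(0,1)$ and $C$ depend only on $n,L,r,R,N$.*

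**Theorem B.** *Let $b\in C^{1,1}$, and let $\mu,\nu$ have densities with values in $[1/\Lambda,\Lambda]$. Then $u\in W^{2,1+\varepsilon}(\operatorname{int}X)$ and $T\in W^{1,1+\varepsilon}(\operatorname{int}X)$, and likewise for $v$ and $T^{-1}$. The exponent $\varepsilon>0$ and the bounds on the derivatives depend only on $X,Y,b,\Lambda$.*

Theorem A follows from a pointwise statement, which needs lower bounds on the measures near one pair of points only.

**Theorem C.** *Let $\mu\le m_X$ and $\nu\le m_Y$, where $m_X,m_Y$ are $N$-doubling. Let $(x_0,y_0)\in\Gamma$, and suppose that for some $\lambda,\rho>0$,*
$$\mu\ge\lambda m_X\ \text{ on }X\cap B(x_0,\rho),\qquad \nu\ge\lambda m_Y\ \text{ on }Y\cap B(y_0,\rho).$$
*Then every $(x,y)\in\Gamma$ satisfies*
$$|y-y_0|\le C|x-x_0|^\alpha,\qquad |x-x_0|\le C|y-y_0|^\alpha,$$
*where $\alpha\in(0,1)$ and $C$ depend only on $n,L,r,R,N,\lambda,\rho$.*

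**Theorem D.** *Let $\mu,\nu$ have bounded densities $f,g$. Suppose these are bounded away from zero on relatively open sets $U\subset X$ and $V\subset Y$ respectively.*

1. *The set $\Gamma\cap(U\times V)$ is the graph of a locally bi-Hölder homeomorphism $T$ between relatively open sets $U_0\subset U$ and $V_0\subset V$. Points of $U_0$ and $V_0$ have no other partners. If $V=Y$, then $U_0=U$.*
2. *If $b\in C^2$, the Hölder exponent can be taken to depend only on $n$, $\operatorname{osc}_U\log f$ and $\operatorname{osc}_V\log g$.*

The case $V=Y$ of Theorem D contains the main theorems of [FKM1] and [FKM2], including the cost-independent exponent of the latter. It removes strong convexity, lowers the smoothness of the cost, and allows $U$ to meet $\partial X$.

To my knowledge, Theorems A and B are new even for smooth non-negatively cross-curved costs. For costs as rough as those allowed here, their interior conclusions appear to be new as well. We do not seek sharp exponents.

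**Example.** The hypotheses do allow rough costs. Let $A_1,A_2\in C^1(\mathbb R^n)$ be convex and coercive, with negative minima and Lipschitz constants less than $1$. Put
$$b(x,y)=x\cdot y+A_1(x)A_2(y),\qquad X=\{A_1\le0\},\qquad Y=\{A_2\le0\}.$$
This cost is equivalent to the squared distance between two convex graphs, considered for smooth graphs in [MTW]. The map $q_y(x)=x+A_1(x)\nabla A_2(y)$ is a bi-Lipschitz homeomorphism of $\mathbb R^n$. The function $A_1\circ q_y^{-1}$ is convex, since its epigraph is $\{(q,t):A_1(q-t\nabla A_2(y))\le t\}$. Moreover
$$b(x,y')-b(x,y)=q_y(x)\cdot(y'-y)+A_1(x)\big[A_2(y')-A_2(y)-\nabla A_2(y)\cdot(y'-y)\big],$$
and the bracket is nonnegative. With the symmetric statements, this gives (H1)–(H3).

**Method and credits.** Caffarelli's boundary theory uses centred sections of a potential extended to $\mathbb R^n$. No such extension is available here. We instead prove a quasi-triangle inequality for $D$ (Proposition 3), working entirely inside $X\times Y$ and without an Alexandrov estimate.

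Convexity of sections in the charts is due to [FKM1] and Liu [Li]. Comparing the masses of a section and of its polar set goes back to [C2, JS]. Lemma 1(c) is a weak form of the quantitative quasiconvexity of [GK], which Jeong [Je] derives from Loeper's condition for $C^2$ costs. Section 6 adapts an argument of Forzani and Maldonado [FM]. The covering scheme of Section 7 follows De Philippis–Figalli–Savin [DFS].

## 2. Quantifying quasiconvexity

Write $q_t=(1-t)q_0+tq_1$. A function $\varphi$ on a convex set is **$\kappa$-convex** if it is quasiconvex and, for all $q_0,q_1$,
$$\varphi(q_t)\le\kappa\varphi(q_0)+(1-\kappa)\max\{\varphi(q_0),\varphi(q_1)\}\qquad(0\le t\le\kappa).$$
This property is preserved by adding constants, multiplying by positive constants, and taking finite-valued suprema. Applying it $k$ times, with $t=s^k$ or $1-t=(1-s)^k$ and $s\le\kappa$, gives
$$\varphi(q_t)-\varphi(q_0)\le(1-\kappa)^k\big(\varphi(q_1)-\varphi(q_0)\big)_+\quad\text{if }t\le\kappa^k,\tag{2.1}$$
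$$\varphi(q_t)\le\kappa^k\varphi(q_0)\quad\text{if }\varphi\le0\text{ and }1-t\ge(1-\kappa)^k.\tag{2.2}$$

**Lemma 1.** *Let $y,y'\in Y$, $\ell=|y-y'|$ and $Q=X_y$. Let $\varphi:Q\to\mathbb R$ be $b(\cdot,y')-b(\cdot,y)$ in the chart $q_y$. Then:*

* *(a) $\varphi$ is $L^2\ell$-Lipschitz;*
* *(b) if $B(q,s)\subset Q$, then $\max_{B(q,s)}\varphi\ge\varphi(q)+s\ell/L^2$;*
* *(c) $\varphi$ is $\kappa$-convex, with $\kappa=r/(4L^4R)$.*

*The same holds with $X$ and $Y$ exchanged.*

*Proof.* We may assume $\ell>0$. By (H1), the $x$-gradient of $b(\cdot,y')-b(\cdot,y)$ has norm in $[\ell/L,L\ell]$. Integrating along the preimage of a segment gives (a).

For (b), let $0<\sigma<\ell/L^2$, and let $q'$ maximize $\varphi-\sigma|\cdot-q|$ on $B(q,s)$. Suppose $|q'-q|<s$. Then $q_y^{-1}(q')\in\operatorname{int}X$. Moving this point a distance $t$ in the direction of the gradient raises $\varphi$ by at least $t\ell/L-o(t)$, and moves $q'$ by at most $Lt$. This contradicts maximality. So $|q'-q|=s$ and $\varphi(q')\ge\varphi(q)+\sigma s$. Now let $\sigma\uparrow\ell/L^2$.

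For (c), divide $\varphi$ by $L^2\ell$, so that it is $1$-Lipschitz. By (H3) we may assume $a=\varphi(q_1)-\varphi(q_0)>0$. Put $\varepsilon=a/R\le1$ and take $B(z,r)\subset Q$.

The ball $(1-\varepsilon)q_0+\varepsilon B(z,r)\subset Q$ lies within distance $a$ of $q_0$, so $\varphi\le\varphi(q_1)$ on it. By quasiconvexity, $\varphi\le\varphi(q_1)$ on $B(w,\varepsilon r/2)$, where $w=q_{1/2}+\frac\varepsilon2(z-q_0)$. By (b),
$$\varphi(w)\le\varphi(q_1)-\frac{\varepsilon r}{2L^4}=\varphi(q_0)+(1-2\kappa)a .$$
By quasiconvexity, for $t\le\frac12$ the same bound holds at
$$(1-2t)q_0+2tw=q_t+t\varepsilon(z-q_0).$$
This point is within distance $ta$ of $q_t$. Hence $\varphi(q_t)\le\varphi(q_0)+(1-2\kappa+t)a$, which gives the claim for $t\le\kappa$. ∎

Up to an additive constant, the function in Lemma 1 is $D(\cdot,y)-D(\cdot,y')$. In particular,
$$|D(x,y)-D(x,y')-D(x',y)+D(x',y')|\le L^3|x-x'|\,|y-y'|.\tag{2.3}$$
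Also $D(\cdot,y)=\max_{y'}[D(\cdot,y)-D(\cdot,y')]$ is $\kappa$-convex in the chart $q_y$. Likewise $D(x,\cdot)$ is $\kappa$-convex in the chart $p_x$. So for $h>0$ the *sections*
$$S(y,h)=\{x\in X:D(x,y)\le h\},\qquad\Sigma(x,h)=\{y\in Y:D(x,y)\le h\}$$
are convex bodies in the charts $q_y$ and $p_x$ respectively.

## 3. A Harnack-type lemma

**Lemma 2.** *Let $m$ be $N$-doubling on a convex body $K$, and let $0<\eta<1$. There are $H=H(n,N,\kappa,\eta)$ and a compact set $K'\subset K$ with $m(K\setminus K')<\eta\,m(K)$ such that the following holds. If $a>0$, $\varphi$ is $\kappa$-convex, $\varphi\le a$ on $K$, and $\varphi\ge-a$ at some point of $K'$, then $\varphi\ge-Ha$ on $K$.*

*Such a point of $K'$ exists whenever $m(\{\varphi\ge-a\})\ge\eta\,m(K)$.*

*Proof.* The statement is affine invariant, so by John's lemma we may assume $B(0,1)\subset K\subset B(0,n)$. Doubling gives $m(K\cap B(q,2s))\le Nm(K\cap B(q,s))$ for $q\in K$.

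We first show, by a standard porosity argument, that $A_s=\{q\in K:\operatorname{dist}(q,\partial K)<s\}$ has small measure. Let $s\le\frac14$. Choose a maximal set of points $q_i\in A_s$ with mutual distances greater than $s$, and put $z_i=(1-2s)q_i$. Then $B(z_i,2s)\subset K$ and $|z_i-q_i|\le2ns$. So the balls $B(z_i,s/4)$ are disjoint and lie in $A_{4ns}\setminus A_s$, while the balls $B(z_i,4ns)$ cover $A_s$.

Fix $j$ with $2^j\ge16n$. Then $m(A_s)\le N^jm(A_{4ns}\setminus A_s)$, that is,
$$m(A_s)\le\frac{N^j}{1+N^j}\,m(A_{4ns}).$$
Iterating, we find $s=s(n,N,\eta)$ with $m(A_s)<\eta\,m(K)$. Set $K'=K\setminus A_s$.

Let $q'\in K'$ satisfy $\varphi(q')\ge-a$, and let $q_0\in K$. Then $q_1=q'+\frac s{2n}(q'-q_0)$ lies in $K$, and $q'=q_t$ with $t=2n/(2n+s)$. Applying (2.2) to $\varphi-a$ gives $-2a\le\kappa^k(\varphi(q_0)-a)$, with $k=k(n,s,\kappa)$. So $H=2\kappa^{-k}$ works. ∎

The restriction of an $N$-doubling measure on $Q$ to a convex body $K\subset Q$ is again $N$-doubling. It is nonzero because $K$ contains a small homothetic copy of $Q$.

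## 4. The quasi-triangle inequality

In Sections 4 and 5 we assume the hypotheses of Theorem C.

If $K\ni x_0$ is a convex body in some chart, then its image under the homothety with centre $x_0$ and ratio $2^{-k}\le\rho/(LR)$ lies in $B(x_0,\rho)$. The same holds at $y_0$. Hence, with $\lambda'=\lambda N^{-k}$,
$$\mu(K)\ge\lambda'm_X(K)\ \text{ if }x_0\in K\subset X,\qquad\nu(K)\ge\lambda'm_Y(K)\ \text{ if }y_0\in K\subset Y,\tag{4.1}$$
whenever $K$ is a convex body in some chart.

**Proposition 3.** *There is $C_0=C_0(n,\kappa,N,\lambda')\ge1$ such that, for all $x\in X$ and $y\in Y$, each of the three numbers*
$$D(x,y),\qquad D(x,y_0),\qquad D(x_0,y)$$
*is at most $C_0$ times the sum of the other two.*

*Proof.* It suffices to show that if two of them are at most $h>0$, then the third is at most $Ch$. Constants depend only on $n,\kappa,N,\lambda'$. Put
$$\delta(x,y)=D(x,y_0)+D(x_0,y)-D(x,y),\qquad\Sigma=\Sigma(x_0,h),$$
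$$P(a)=\{x\in X:\delta(x,y)\le a\text{ for all }y\in\Sigma\}.$$
The functions $\delta(\cdot,y)$ vanish at $x_0$, are uniformly Lipschitz, and are $\kappa$-convex in the chart $q_{y_0}$. So for $a>0$, $P(a)$ is a convex body in that chart, and it contains $x_0$.

**Step 1.** *For each $A\ge1$, we have $m_X(P(Ah))\le C_A\,\nu(\Sigma)$.*

Let $x\in P(h/2)$. The set $W=\{y\in Y:D(x,y)\le D(x,y_0)\}$ is convex in the chart $p_x$, hence connected. It contains $y_0$ and all partners of $x$. For $y\in W\cap\Sigma$ we have
$$D(x_0,y)\le\delta(x,y)\le h/2 .$$
So on $W$ the continuous function $D(x_0,\cdot)$ omits the values in $(h/2,h]$. It vanishes at $y_0$, and therefore $W\subset\Sigma$.

Thus all partners of points of $P(h/2)$ lie in $\Sigma$, which gives $\mu(P(h/2))\le\nu(\Sigma)$. By (2.1), a homothety with centre $x_0$ and ratio $2^{-j}$, where $j=j(A,\kappa)$, maps $P(Ah)$ into $P(h/2)$. By doubling and (4.1),
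$$m_X(P(Ah))\le N^jm_X(P(h/2))\le(N^j/\lambda')\,\nu(\Sigma).$$

**Step 2.** *There is $C_1\ge1$ with the following property. If $\bar x\in X$, $a>0$, and $K=\Sigma(\bar x,a)$ contains $y_0$, then the set*
$$G(\bar x,a)=\{x\in X:D(x,\cdot)\le C_1a\text{ on }K\}$$
*satisfies $m_X(G(\bar x,a))\ge\frac{\lambda'}2m_Y(K)$.*

Apply Lemma 2 to $m_Y$ on $K$, in the chart $p_{\bar x}$, with $\eta=\lambda'/2$. By (4.1),
$$\nu(K')\ge\nu(K)-m_Y(K\setminus K')\ge\tfrac{\lambda'}2m_Y(K).$$
Let $x$ be a partner of some $y'\in K'$. The $\kappa$-convex function $D(\bar x,\cdot)-D(x,\cdot)$ is at most $a$ on $K$ and is nonnegative at $y'$. So it is at least $-Ha$ on $K$. This shows $x\in G(\bar x,a)$ with $C_1=H+1$. Hence $\nu(K')\le\mu(G(\bar x,a))\le m_X(G(\bar x,a))$.

**Step 3.** *If $D(x,y_0)\le h$ and $D(x_0,y)\le h$, then $D(x,y)\le C_2h$, for some $C_2\ge1$.*

Let $G=G(x_0,h)$ and $P=P((C_1+1)h)$. Since $y_0\in\Sigma$, we have
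$$-C_1h\le\delta\le(C_1+1)h\quad\text{on }G\times\Sigma .$$
In particular $G\subset P$. By Steps 2 and 1,
$$m_X(G)\ge\tfrac{\lambda'}2\nu(\Sigma)\ge C^{-1}m_X(P).$$
Since $y\in\Sigma$, Lemma 2 applies to $\delta(\cdot,y)$ on $P$ and gives $\delta(\cdot,y)\ge-Ch$ there. Now $\delta(x,\cdot)\le2h$ on $\Sigma$, so $x\in P$. Therefore $D(x,y)\le2h-\delta(x,y)\le C_2h$.

**Step 4.** *If $D(x,y_0)\le h$ and $D(x,y)\le h$, then $D(x_0,y)\le Ch$.*

The section $K=\Sigma(x,C_2h)$ contains $y$, and it contains $\Sigma$ by Step 3. Every $x'\in G(x,C_2h)$ has $D(x',y_0)\le C_1C_2h$, and so belongs to $P((C_1C_2+1)h)$. By Steps 2 and 1,
$$m_Y(K)\le C\,m_X\big(P((C_1C_2+1)h)\big)\le C\,\nu(\Sigma)\le C\,m_Y(\Sigma).$$
The function $D(x,\cdot)-D(x_0,\cdot)$ is $\kappa$-convex in the chart $p_x$. It is at most $C_2h$ on $K$ and at least $-h$ on $\Sigma$. By Lemma 2 it is at least $-Ch$ on $K$. Evaluating at $y$ proves the claim.

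The remaining case is Step 4 with $X$ and $Y$ exchanged. ∎

**Remark 4 (locality).** For a given $h$, the proof uses $\kappa$-convexity, doubling, and the comparisons of $\mu,\nu$ with $m_X,m_Y$ only inside certain sets. These are $P(Ah)$, the sections $\Sigma(x,Ah)$ with $x\in S(y_0,h)$, and their counterparts with $X$ and $Y$ exchanged. Here $A=A(n,\kappa,N,\lambda')$. Outside these sets only quasiconvexity is used.

## 5. Hölder estimates

Write $S(h)=S(y_0,h)$ and $w(h)=\max_{x\in S(h)}|x-x_0|$. Set
$$A=\frac{2L^2C_0(1+3C_0)}r,\qquad\Theta=3C_0^2,\qquad\varepsilon_0=\frac1{L^4RA}.$$

**Lemma 5.** *If $w(h)\ge Ah$, then $S(\Theta h)$ contains a point at distance at least $\varepsilon_0w(h)$ from $S(h)$.*

*Proof.* Let $x_1\in S(h)$ attain $w=w(h)$, and put $s=Ah/w\le1$. By convexity, $Y_{x_0}$ contains a ball of radius $sr$ whose points are within distance $sR$ of $p_{x_0}(y_0)$. By Lemma 1(b), $\delta(x_1,\cdot)$ oscillates by at least $srw/L^2$ on this ball. So at some point $y_1$ of the ball,
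$$|\delta(x_1,y_1)|\ge\frac{Ahr}{2L^2}=C_0(1+3C_0)h .$$
Proposition 3 gives $|\delta(x_1,y_1)|\le C_0(h+D(x_0,y_1))$. Hence $D(x_0,y_1)\ge3C_0h$. On the segment from $y_0$ to $y_1$ in the chart $p_{x_0}$ there is therefore a point $y$ with
$$D(x_0,y)=3C_0h,\qquad|y-y_0|\le LRAh/w .$$

Let $x$ be a partner of $y$. By Proposition 3, $x\in S(\Theta h)$. For any $x'\in S(h)$, Proposition 3 gives $3C_0h\le C_0(h+D(x',y))$, so $D(x',y)\ge2h$. By (2.3),
$$h\le D(x',y)-D(x',y_0)+D(x,y_0)-D(x,y)\le L^3|x-x'|\cdot LRAh/w .$$
Thus $|x-x'|\ge\varepsilon_0w$. ∎

**Proof of Theorem C.** Fix an integer $J>(1+4/\varepsilon_0)^n$. Suppose $w(h)\ge A\Theta^Jh$. Then Lemma 5 applies at the heights $h,\Theta h,\dots,\Theta^{J-1}h$. It yields $J$ points of $S(\Theta^Jh)$ with mutual distances at least $\varepsilon_0w(h)$. By volume comparison, they do not fit in a ball of radius $2w(h)$. Hence, for every $h>0$,
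$$w(h)\le\max\{\tfrac12w(\Theta^Jh),\ A\Theta^Jh\}.$$
Let $\beta=\log2/\log\Theta^J\in(0,\frac12)$. Since $w\le LR$, iteration gives $w(h)\le Ch^\beta$. Together with the symmetric statement, this means
$$|x-x_0|\le CD(x,y_0)^\beta,\qquad|y-y_0|\le CD(x_0,y)^\beta\qquad(x\in X,\ y\in Y).\tag{5.1}$$
If $(x,y)\in\Gamma$, then (2.3) gives $D(x,y_0)+D(x_0,y)\le L^3|x-x_0|\,|y-y_0|$. Inserting this in (5.1) proves the theorem with $\alpha=\beta/(1-\beta)$. ∎

**Proof of Theorem A.** Theorem C applies at every point of $\Gamma$, with $m_X=\mu$, $m_Y=\nu$, $\lambda=1$ and $\rho=LR$. Every point has a partner, so $\Gamma$ is the graph of a bijection satisfying the stated estimates. Every optimal plan is concentrated on this graph. ∎

**Proof of Theorem D(1).** Take for $m_X,m_Y$ suitable multiples of Lebesgue measure. Theorem C applies at every point of $\Gamma\cap(U\times V)$. So points of the projections $U_0,V_0$ of this set have unique partners, and the resulting bijection is a homeomorphism.

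Since $\Gamma$ is compact, all partners of points near $x_0\in U_0$ are near $Tx_0$, and hence lie in $V$. So $U_0$ is relatively open, and so is $V_0$. On compact subsets of $U_0$ the radius $\rho$ can be chosen uniformly, which gives the local Hölder estimates. If $V=Y$, every point of $U$ has a partner in $V$. ∎

## 6. A universal exponent for $C^2$ costs

**Lemma 6.** *Let $b\in C^2$ and $\varepsilon>0$. There is $d_0>0$ such that all the functions $\varphi$ of Lemma 1 satisfy*
$$\varphi(q_{1/2})\le\varphi(q_0)+(\tfrac12+\varepsilon)\big(\varphi(q_1)-\varphi(q_0)\big)_+\quad\text{whenever }|q_1-q_0|\le d_0.$$

*Proof.* Divide $\varphi$ by $\ell=|y-y'|>0$. By (H1), $\nabla^2_{xy}b$ is invertible on $X\times Y$, so $\varphi$ is $C^1$ and $L^{-2}\le|\nabla\varphi|\le L^2$. The gradients $\nabla\varphi$ have a common modulus of continuity. To see this, write $\nabla_xb(x,y')-\nabla_xb(x,y)$ as the integral of $\nabla^2_{xy}b(x,\cdot)$ along a path in $Y$ of length at most $L^2\ell$, chosen independently of $x$.

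We may assume $a=\varphi(q_1)-\varphi(q_0)>0$ and $d_0\le r/2$. Take $B(z,r)\subset Q$. Choose $z'\in B(z,r/2)$ so that $e=z'-q_0$ and $\sigma=\nabla\varphi(q_0)\cdot e$ satisfy $|\sigma|\ge r/(2L^2)$. Since $q_t+e\in B(z,r)$, we have $q_t+se\in Q$ for $s,t\in[0,1]$.

Fix $0<\eta<\frac12$. Since $a\le L^2d_0$, for small $d_0$ we have $2a/|\sigma|\le1$ and
$$1-\eta\le\frac{\nabla\varphi(q_t+se)\cdot e}{\sigma}\le1+\eta\qquad(0\le t\le1,\ \ 0\le s\le2a/|\sigma|).$$

If $\sigma>0$, then $\varphi(q_0+se)=\varphi(q_1)$ for some $s$ in this range with $s\ge a/((1+\eta)\sigma)$. Quasiconvexity gives $\varphi(q_{1/2}+\frac s2e)\le\varphi(q_1)$. So $\varphi(q_{1/2})\le\varphi(q_1)-\frac{1-\eta}{1+\eta}\cdot\frac a2$.

If $\sigma<0$, then $\varphi(q_1+se)=\varphi(q_0)$ for some $0\le s\le a/((1-\eta)|\sigma|)$. Quasiconvexity gives $\varphi(q_{1/2}+\frac s2e)\le\varphi(q_0)$. So $\varphi(q_{1/2})\le\varphi(q_0)+\frac{1+\eta}{1-\eta}\cdot\frac a2$.

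Taking $\eta$ small finishes the proof. ∎

**Proof of Theorem D(2).** Fix a compact set $E\subset U_0$. Let $x_0\in E$ and $y_0=Tx_0$. All estimates below are uniform in $x_0\in E$. Call a constant *universal* if it depends only on $n$ and the two oscillations.

*A universal constant in Proposition 3.* On small enough neighbourhoods of $x_0$ and $y_0$, the hypotheses of Proposition 3 hold with universal parameters:

* $\kappa=\frac14$, by Lemma 6 and quasiconvexity;
* $N=2^{n+1}$ for $m_X=(\operatorname{ess\,sup}_Uf)\,dx$ and $m_Y=(\operatorname{ess\,sup}_Vg)\,dy$, since the Jacobians of the charts are equicontinuous;
* $\lambda'=\exp(-\max\{\operatorname{osc}_U\log f,\ \operatorname{osc}_V\log g\})$.

For fixed $A$, the sets in Remark 4 shrink to $x_0$ or $y_0$ as $h\to0$. Indeed, use Proposition 3 and (5.1) with their original, non-universal constants. For $x\in S(y_0,h)$ we have $\Sigma(x,Ah)\subset\Sigma(x_0,C_0(A+1)h)$. A homothety of fixed ratio maps $P(Ah)$ into $P(h/2)$. Finally $P(h/2)\subset S(y_0,C_0h)$, because its points have partners in $\Sigma(x_0,h)$.

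By Remark 4, there is a universal $C_*\ge1$ such that
$$D(x',y_0)\le C_*D(x_0,y')\quad\text{for all }(x',y')\in\Gamma\text{ with }x'\text{ close enough to }x_0.\tag{6.1}$$

*Decay along segments.* Let $x$ be close to $x_0$. Let $x'$ be the midpoint of $x_0$ and $x$ in the chart $q_{y_0}$, and let $y'$ be a partner of $x'$. Lemma 6 for $\delta(\cdot,y')$, with $\varepsilon=1/(16C_*)$, gives
$$D(x',y_0)+D(x_0,y')\le(\tfrac12+\varepsilon)\big(D(x,y_0)+D(x_0,y')\big).$$
By (6.1),
$$D(x',y_0)\le2^{-1-\alpha_*}D(x,y_0),\qquad\text{where }\ 2^{\alpha_*}=\frac{1+1/(4C_*)}{1+1/(8C_*)}.$$
The exponent $\alpha_*>0$ is universal. By iteration, for $0<s\le1$,
$$D(x,y_0)\le Cs^{1+\alpha_*}\quad\text{if }q_{y_0}(x)\in(1-s)q_{y_0}(x_0)+sX_{y_0}.\tag{6.2}$$

*Comparing two base points.* Let $x_1\in E\setminus\{x_0\}$ be close to $x_0$. Put $y_1=Tx_1$ and $s=8L|x_1-x_0|/r$. By continuity of $T$, the sup norm and the Lipschitz constant of $e=q_{y_1}-q_{y_0}$ tend to $0$ with $s$. Take $B(z,r)\subset X_{y_0}$. By convexity, $B(z,r/2)\subset X_{y_1}$ for small $s$.

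Given $z'\in B(z,r/8)$, define $x$ and $z''$ by
$$q_{y_0}(x)=(1-s)q_{y_0}(x_0)+sz',\qquad q_{y_1}(x)=(1-s)q_{y_1}(x_1)+sz''.$$
Then $|x-x_1|\le Cs$ and
$$s(z''-z')=e(x)-(1-s)e(x_1)-(1-s)\big(q_{y_0}(x_1)-q_{y_0}(x_0)\big).$$
So $|z''-z'|\le r/8+o(1)$, and hence $z''\in X_{y_1}$.

Thus (6.2) applies to $x$ from both base points. It gives $|D(\cdot,y_0)-D(\cdot,y_1)|\le Cs^{1+\alpha_*}$ on a ball of radius $sr/8$ in the chart $q_{y_0}$. By Lemma 1(b), $|y_1-y_0|\le Cs^{\alpha_*}$. The estimate for $T^{-1}$ is symmetric. ∎

## 7. Sobolev regularity up to the boundary

We now prove Theorem B. In this section $c,C$ denote positive constants depending only on $X,Y,b,\Lambda$, and $\Omega=\operatorname{int}X$.

By Theorem A, $T$ is a homeomorphism, so it maps $\Omega$ onto $\operatorname{int}Y$. It changes Lebesgue measure by a factor in $[\Lambda^{-2},\Lambda^2]$. We have $\nabla u(x)=\nabla_xb(x,Tx)$ on $\Omega$, so $\nabla u$ is $\alpha$-Hölder. If $n=1$, then $T$ is bi-Lipschitz and the theorem follows. Assume $n\ge2$.

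### 7.1 Sections

Put
$$S_h(x)=S(Tx,h),\qquad a(x,h)=1+\frac{(\operatorname{diam}\Sigma(x,h))^2}h .$$
Proposition 3 and (5.1) hold at every point of $\Gamma$, with uniform constants. Proposition 3 gives
$$T(S_h(x))\subset\Sigma(x,C_0h),\qquad T^{-1}(\Sigma(x,h))\subset S_{C_0h}(x),\tag{7.1}$$
and, with $\Theta=3C_0^2$,
$$S_h(x)\cap S_{h'}(x')\ne\emptyset\ \text{ and }\ h'\le2h\quad\Longrightarrow\quad x'\in S_{\Theta h}(x).\tag{7.2}$$
By (2.1), each section contains, in its chart, a homothetic copy of fixed ratio of the section of twice the height. Hence
$$|S_{2h}(x)|\le C|S_h(x)|,\qquad\tfrac12a(x,h)\le a(x,2h)\le Ca(x,h).\tag{7.3}$$

Let $d(x)=\operatorname{dist}(x,\partial X)$ and $\bar h(x)=c\,d(x)^{1/\beta}$. By (5.1), for small $c$ we have $S_{2\Theta\bar h(x)}(x)\subset\Omega$ for all $x\in\Omega$. By (7.1), also $\Sigma(x,\bar h(x))\subset\operatorname{int}Y$.

### 7.2 The Hessian measure

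Let $L'$ bound the Lipschitz constants of the maps $\nabla_xb(\cdot,y)$. Then $\nabla^2u\ge-L'I$ in $\Omega$ as distributions. So
$$M=\Delta u+(nL'+1)\,dx$$
is a measure with $M\ge dx$ and $|\nabla^2u|\le CM$. Let $F\ge1$ be a Borel density of its absolutely continuous part.

If $B(x,2s)\subset\Omega$, integration by parts against a cutoff gives $M(B(x,s))\le Cs^{n-1+\alpha}$, because $\nabla u$ is $\alpha$-Hölder. Since $X$ is a bi-Lipschitz image of a convex body, $|\Omega\cap\{d<3s\}|\le Cs$. So $\Omega\cap\{s\le d<2s\}$ is covered by $Cs^{1-n}$ balls of radius $s/4$ centred in it. Summing over dyadic $s$ gives
$$M(\Omega\cap\{d<s\})\le Cs^\alpha,\qquad M(\Omega)\le C.\tag{7.4}$$

By Alexandrov's theorem there is a Borel set of full measure in $\Omega$, whose points we call *regular*, with the following property. If $x$ is regular, then $D(x',Tx)\le CF(x)|x'-x|^2$ for all $x'$ near $x$.

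Let $x$ be regular, $y=Tx$ and $y'\in Y$. Apply Lemma 1(b) to $D(\cdot,y)-D(\cdot,y')$ on the ball of small radius $s$ about $q_y(x)$. This gives
$$CF(x)s^2\ge-D(x,y')+s|y'-y|/L^2 .$$
Choosing $s=c|y'-y|/F(x)$, we obtain
$$D(x,y')\ge c\,|y'-Tx|^2/F(x)\quad\text{for all }y'\text{ near }Tx.\tag{7.5}$$

### 7.3 Two estimates on interior sections

**Lemma 7.** *If $x_0\in\Omega$ and $0<h\le\bar h(x_0)$, then $M(S_{\Theta h}(x_0))\le C\,a(x_0,h)\,|S_h(x_0)|$.*

*Proof.* Let $\tilde u=D(\cdot,Tx_0)$ and $\zeta=(2-\tilde u/(\Theta h))_+$. The function $\zeta$ is Lipschitz, is supported in $S=S_{2\Theta h}(x_0)\subset\Omega$, and is at least $1$ on $S_{\Theta h}(x_0)$. The measure $M-\Delta\tilde u$ has bounded density, so
$$\int\zeta\,dM\le\frac1{\Theta h}\int_S|\nabla\tilde u|^2\,dx+C|S| .$$
On $S$ we have $|\nabla\tilde u(x)|\le L|Tx-Tx_0|\le L\operatorname{diam}\Sigma(x_0,2C_0\Theta h)$. Now use (7.3). ∎

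**Lemma 8.** *If $x_0\in\Omega$ and $0<h\le\bar h(x_0)$, then*
$$\big|S_h(x_0)\cap\{F>c\,a(x_0,h)\}\big|\ge c\,|S_h(x_0)|.$$

*Proof.* We show that $F\circ T^{-1}>c\,a(x_0,h)$ on a fixed fraction of $\Sigma(x_0,h)$. Applied at height $h/C_0$, this gives the lemma by (7.1) and (7.3).

*Normalization.* Work in the chart $p_{x_0}$. Put $\Phi=D(x_0,\cdot)$ and $K_t=\{\Phi\le t\}$, so that $K_h\subset\operatorname{int}Y_{x_0}$. By (2.1) and John's lemma, after a rigid motion,
$$\Pi\subset K_{h/2}\subset K_h\subset C\Pi,\qquad\Pi=\prod_{i=1}^n[-\ell_i,\ell_i],\qquad\ell_1\ge\dots\ge\ell_n>0.$$
For $x\in T^{-1}(\Sigma(x_0,h))$ let $\varphi_x=\Phi-D(x,\cdot)$. By (7.1) and Proposition 3, $|\varphi_x|\le Ch$ on $K_h$. Since $K_h$ contains a ball of radius $\ell_n$, Lemma 1(b) gives $|x-x_0|\le Ch/\ell_n$. On $K_h$ we have $\Phi=\max_x\varphi_x$. So by Lemma 1(a),
$$\operatorname{Lip}(\Phi|_{K_h})\le Ch/\ell_n.\tag{7.6}$$

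*Good points on level sets.* Let $\Pi'=\prod_{i<n}[-\ell_i,\ell_i]$ and $t\in(h/2,h)$. The function
$$\psi_t(\xi)=\max\{\tau:(\xi,\tau)\in K_t\}$$
is concave on $\Pi'$, with values in $[\ell_n,C\ell_n]$. Since $K_t\subset\operatorname{int}Y_{x_0}$, we have $\Phi(\xi,\psi_t(\xi))=t$.

On $\frac12\Pi'$, concavity gives $|\partial_1\psi_t|\le C\ell_n/\ell_1$. So the mean of $|\partial_{11}\psi_t|$ over $\frac12\Pi'$ is at most $C\ell_n/\ell_1^2$. Hence on at least half of $\frac12\Pi'$, $\psi_t$ is twice differentiable and $|\partial_{11}\psi_t|\le C\ell_n/\ell_1^2$. For such $\xi$, call $p=(\xi,\psi_t(\xi))$ a *good point*.

*$F$ is large at good points.* Let $p$ be a good point and let $x\in X$ be its partner. Then $\varphi_x(p)=t>0$, so $x\ne x_0$. By Lemma 1(b), $p$ is a boundary point of the convex set $\{\varphi_x\le t\}$, which contains $K_t$. A hyperplane supporting this set at $p$ also supports $K_t$. It is therefore the tangent plane to the graph of $\psi_t$. Beyond that plane $\varphi_x>t$, so by continuity $\varphi_x\ge t$ on the plane near $p$.

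For small $s$, the point $p(s)=p+s(e_1+\partial_1\psi_t(\xi)e_n)$ lies in this plane and in $K_h$. Its distance to $K_t$ is at most $Cs^2\ell_n/\ell_1^2$. Let $y(s)\in Y$ be the corresponding point. By (7.6),
$$D(x,y(s))=\Phi(p(s))-\varphi_x(p(s))\le Chs^2/\ell_1^2,\qquad|y(s)-Tx|\ge|s|/L .$$
If $x$ is regular, (7.5) gives $F(x)\ge c\ell_1^2/h$. Since $F\ge1$, it follows that $F(x)>c\,a(x_0,h)$.

*Counting.* Let $E$ be the Borel set of points of $K_h$ whose partner either is not regular or satisfies $F>c\,a(x_0,h)$. It contains all good points. Consider the Lipschitz map $\Psi(\xi,\tau)=(\xi,\Phi(\xi,\tau))$, whose Jacobian is $|\partial_n\Phi|$. By Fubini's theorem, the area formula and (7.6),
$$c\,h\,\ell_1\cdots\ell_{n-1}\le|\Psi(E)|\le C\frac h{\ell_n}|E| .$$
So $|E|\ge c|K_h|$. Points with a non-regular partner form a null set, and the claim follows. ∎

### 7.4 Proof of Theorem B

We claim that for every Borel set $Z\subset\Omega$ and every $t\ge2$,
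$$M(Z)\le C_3\big(t|Z|+t\,|\{F>ct\}|+t^{-\alpha\beta}\big).\tag{7.7}$$

Let $Z'=Z\cap\{d\ge C't^{-\beta}\}$. For $C'$ large, every $x\in Z'$ satisfies $a(x,\bar h(x))\le1+C/\bar h(x)\le t$. By (7.4), $M(Z\setminus Z')\le Ct^{-\alpha\beta}$.

Let $O\supset Z$ be open. For $x\in Z'$, choose $h_x$ among the heights $2^{-j}\bar h(x)$, $j\ge0$, as follows.

1. If $a(x,\cdot)>t$ at one of these heights, let $h_x$ be the largest such height. Then $t<a(x,h_x)\le2t$ by (7.3).
2. Otherwise, use (5.1) to take $h_x$ so small that $S_{h_x}(x)\subset O$.

By (7.2) and Vitali's covering argument, there are countably many disjoint sections $S_i=S_{h_{x_i}}(x_i)$ such that the sections $S_{\Theta h_{x_i}}(x_i)$ cover $Z'$. Lemma 7 gives $M(Z')\le Ct\sum_i|S_i|$. By Lemma 8, the sections of the first kind have total volume at most $C|\{F>ct\}|$. Those of the second kind have total volume at most $|O|$. Letting $|O|\downarrow|Z|$ proves (7.7).

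Take $|Z|=0$ in (7.7) and let $t\to\infty$. Since $F\in L^1$, we get $M(Z)=0$. Thus $M=F\,dx$.

Next take $Z=\{F>2C_3t\}$. Then $C_3t|Z|\le\frac12M(Z)$, and this term can be absorbed on the left. Put $I(\tau)=\int_{\{F>\tau\}}F\,dx$ and $\tau=ct$. For every sufficiently large constant $A$, we obtain
$$I(A\tau)\le C_4\,\tau\,|\{F>\tau\}|+C_4\tau^{-\alpha\beta}\qquad(\tau\ge2c),$$
with $C_4$ independent of $A$. Moreover
$$\tau\,|\{F>\tau\}|\le I(\tau)-I(A\tau)+I(A\tau)/A .$$
Fixing such an $A\ge2C_4$, we conclude that
$$I(A\tau)\le\frac{C_4}{C_4+1/2}\,I(\tau)+\tau^{-\alpha\beta}.$$
Iteration and (7.4) give $I(\tau)\le C\tau^{-2\varepsilon}$ for $\tau\ge1$, with some $\varepsilon>0$. Hence
$$\int_\Omega F^{1+\varepsilon}\,dx=\varepsilon\int_0^\infty\tau^{\varepsilon-1}I(\tau)\,d\tau\le C .$$
Since $|\nabla^2u|\le CM$, this proves $u\in W^{2,1+\varepsilon}(\Omega)$.

Finally, (H1) gives
$$|Tx-Tx'|\le L\big(|\nabla u(x)-\nabla u(x')|+L'|x-x'|\big).$$
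By the difference quotient characterization of Sobolev spaces, $T\in W^{1,1+\varepsilon}(\Omega)$. The statements for $v$ and $T^{-1}$ follow by symmetry. ∎
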